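# One-Way Functions, Average-Case Hardness, and Nonuniform NP ∩ coNP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether hardness in NP ∩ coNP can be derived from hypotheses that assume no special structure. Our main theorem answers this question for circuits: if NP is hard on average, then NP/poly ∩ coNP/poly ≠ P/poly. The same conclusion follows from the existence of an arbitrary one-way function secure against circuits. No oracle, injectivity, or derandomization hypothesis is used. Under exponential hypotheses we obtain exponential lower bounds.

## 1 Introduction

Some decision problems appear to be intractable even though both of their possible answers have short proofs. The standard examples, such as factoring and the discrete logarithm, owe these proofs to algebraic structure. It is an old question whether such structure is needed, or whether hardness in NP already brings with it hardness in NP ∩ coNP.

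We study this question for circuits. A language is in NP/poly ∩ coNP/poly if it and its complement both have nondeterministic circuits of polynomial size. The issue is whether every such language has deterministic circuits of polynomial size.

Brassard [6] observed that one-way *permutations* yield hard languages in NP ∩ coNP. His argument fails for a general one-way function, because a string outside the range need not have a short proof of that fact. Work beginning with Blum and Impagliazzo [5] indicates that this difficulty is a serious one. In particular, Bitansky, Degwekar, and Vaikuntanathan [4] ruled out fully black-box constructions of hard languages in NP ∩ coNP, even from injective one-way functions together with indistinguishability obfuscation.

Three positive results come close to the question.

- Fortnow, Lutz, and Mayordomo [9] derived inseparable disjoint NP pairs from the hypothesis that NP does not have measure 0 in EXP. The two languages of their pair are not complementary.
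- Hubáček, Naor, and Yogev [13] showed that average-case hardness of NP gives hard total search problems in nonuniform TFNP. These problems may have many solutions, so they do not define languages in NP/poly ∩ coNP/poly.
- Ghosal, Ishai, Korb, Kushilevitz, Lou, and Sahai [11] addressed the question directly. They proved that UP ⊈ RP, which follows from injective one-way functions, implies P ≠ NP ∩ coNP *relative to a random oracle*.

Our main theorem says that, if some language in NP is even mildly hard on average for polynomial-size circuits, then

$$\mathrm{NP/poly}\cap\mathrm{coNP/poly}\neq\mathrm{P/poly}.$$

To our knowledge, this conclusion was not previously known even from injective one-way functions. The conclusion is nonuniform, as is that of [13]. We do not prove that the hypothesis implies P ≠ NP ∩ coNP.

The proof starts from the key idea of [9]. An unpredictable language in NP is a supply of coin tosses, any monotone condition on these tosses is again in NP, and the statistics of the tosses can enforce a promise. We use this idea twice: once to make two languages disjoint, and once to certify that a given string lies in their union.

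Several other ideas in the proof are borrowed.

- Putting a proof of the promise into the input comes from [11].
- Our certificates are a form of the witness-indistinguishable proofs of Dwork and Naor [7], built on a variant of the hidden-cycle proof of Feige, Lapidot, and Shamir [8]. Ball, Dachman-Soled, and Kulkarni [3] introduced Nisan–Wigderson designs to handle inefficient provers in such proofs, and Ball and Dachman-Soled [2] obtained such proofs from one-way functions and other hard-to-invert functions. We give a direct construction from mild average-case hardness.
- Treating a successful attack on such a proof as a refutation of a false statement is due to Kuykendall and Zhandry [17]. A related idea is central to Ilango [14]. Both works assume efficient provers and statements that are hard to refute.

Our argument needs neither of these last two assumptions. The inefficient part of our prover does not depend on the statement, so samples of it can be wired into a circuit. And if all false statements are easy to refute, then the original hard language is itself in NP/poly ∩ coNP/poly.

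Section 4 derives the same conclusion from one-way functions and gives an exponential version. Figure 1 collects the implications. Section 5 discusses the role of advice.

## 2 Preliminaries

Logarithms have base 2, and $[k]=\{1,\dots,k\}$. Each occurrence of $\mathrm{poly}(\cdot)$ denotes a fixed polynomial that depends on nothing but its displayed arguments. In a hypothesis, it denotes a sufficiently large such polynomial.

Circuits have fan-in at most two and may use constants. Their size counts all gates, including inputs, and fixing an input does not increase it. We write $\mathrm{size}(f)$ for the least size of a circuit computing the Boolean function $f$. We write $\mathrm{nsize}(f)$ for the least size of a circuit $\Phi$ such that $f(x)=1$ if and only if $\Phi(x,w)=1$ for some *witness* $w$. Finally,

$$\mathrm{bisize}(f)=\max\{\mathrm{nsize}(f),\mathrm{nsize}(\neg f)\}.$$

We identify sets with their characteristic functions, and $L_n$ is the restriction of a language $L$ to length $n$. Polynomial bounds on $\mathrm{size}(L_n)$, $\mathrm{nsize}(L_n)$, and $\mathrm{bisize}(L_n)$ define P/poly, NP/poly, and NP/poly ∩ coNP/poly, respectively.

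For random strings $X$ and $Y$, we write $X\approx_{S,\varepsilon}Y$ if $|\Pr[D(X)=1]-\Pr[D(Y)=1]|\le\varepsilon$ for every circuit $D$ of size at most $S$.

**Definition 2.1.**

1. A Boolean function is *$\delta$-hard for size $S$* if every circuit of size at most $S$ disagrees with it on more than a $\delta$ fraction of inputs.
2. A language $R$ is *hard on average* if there is a constant $c$ such that, for every $k$, the function $R_n$ is $n^{-c}$-hard for size $n^k$ for infinitely many $n$.

We quote two results. The first is the hard-core lemma.

**Lemma 2.2** (Impagliazzo [15]; see [1, Chapter 19]). *If $R:\{0,1\}^n\to\{0,1\}$ is $\delta$-hard for size $\mathrm{poly}(n,S,1/\gamma,1/\delta)$, then there is a distribution $H$, with $H(x)\le 2^{-n}/\delta$ for all $x$, under which every circuit of size at most $S$ agrees with $R$ with probability at most $\frac12+\gamma$.*

The second is the NP-completeness of three-dimensional matching, whose standard proof also transforms witnesses. A *matching* is a set of triples, no two of which agree in any coordinate. A *perfect matching* of $T\subseteq[k]^3$ is a matching $M\subseteq T$ with $k$ elements. One may enlarge $k$ freely by adding triples $(i,i,i)$ on new points.

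**Lemma 2.3** (see [10]). *For each $m$ there is a power of two $k$, with $2\le k\le\mathrm{poly}(m)$, having the following property. For every circuit $\Phi(x,w)$ of size at most $m$, there are circuits of size $\mathrm{poly}(m)$ computing sets $T(x),M(x,w)\subseteq[k]^3$ such that*

1. *if $\Phi(x,w)=1$, then $M(x,w)$ is a perfect matching of $T(x)$;*
2. *if $x$ has no witness, then $T(x)$ has no perfect matching.*

We also use the designs of Nisan and Wigderson [18]. For all $N,t\ge1$, fix sets $I_1,\dots,I_t\subseteq[2N^2]$ of size $N$ with $|I_i\cap I_{i'}|\le\log t$ for $i\neq i'$. If $t\ge 2^N$, the sets may all be equal. Otherwise, take graphs of distinct polynomials of degree at most $\lfloor\log t\rfloor$ on $N$ points of a field whose size is in $(N,2N]$.

An *$(N,t)$-design* is a list of maps

$$y_i(\rho)=\rho|_{I_i}\oplus\theta_i\qquad(1\le i\le t),$$

where $\rho\in\{0,1\}^{2N^2}$ is the *seed* and $\theta_1,\dots,\theta_t\in\{0,1\}^N$ are fixed *shifts*. If the shifts are chosen at random, then for each fixed seed the strings $y_i(\rho)$ are independent and uniform.

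**Lemma 2.4.** *Let $F,F'$ be randomized maps from $\{0,1\}^N$ to $\{0,1\}^L$, not necessarily efficient. Suppose that $(y,F(y))\approx_{S',\varepsilon}(y,F'(y))$ for uniform $y$, where $S'=S+\mathrm{poly}(N,t,L)$. Then, for every $(N,t)$-design and uniform $\rho$,*

$$\big(\rho,F(y_1(\rho)),\dots,F(y_t(\rho))\big)\approx_{S,t\varepsilon}\big(\rho,F'(y_1(\rho)),\dots,F'(y_t(\rho))\big),$$

*where different evaluations use independent randomness.*

*Proof.* Replace $F$ by $F'$ in one position at a time. If the conclusion fails, a circuit of size at most $S$ detects the replacement in some position $i$ with advantage greater than $\varepsilon$. Fix the bits of $\rho$ outside $I_i$, and the randomness of the other evaluations, so as to preserve this advantage.

Now $y=y_i(\rho)$ is uniform, and $\rho$ is computed from $y$ with negations and constants. Each other position depends on at most $\log t$ bits of $y$, so it can be read from a table with at most $t$ rows. This gives a circuit of size at most $S'$ that contradicts the hypothesis. ∎

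Our last preliminary puts the equality that we wish to refute into finite form.

**Lemma 2.5.** *If NP/poly ∩ coNP/poly = P/poly, then there is an integer $e\ge1$ such that $\mathrm{size}(h)\le m^e$ whenever $m\ge2$ and $\mathrm{bisize}(h)\le m$.*

*Proof.* Otherwise, choose a counterexample $(h_e,m_e)$ for each $e$. Only finitely many functions satisfy any given bound on bisize, so $m_e\to\infty$. Pass to a subsequence on which $m_e$ increases. Let $L$ be $h_e$, padded with dummy variables, at length $m_e$, and let $L$ be empty at all other lengths. Then $L$ is in NP/poly ∩ coNP/poly but not in P/poly. ∎

## 3 Complementary Pairs and the Average-Case Hardness of NP

In this section we prove that a language in NP that is hard on average yields a language in NP/poly ∩ coNP/poly with no polynomial-size circuits. The following notion takes the place of the p-random language used in [9].

**Definition 3.1.** An *$(S,\varepsilon)$-coin* is a Boolean function $f$ that takes each value on exactly half of its inputs and satisfies $U_0\approx_{S,\varepsilon}U_1$, where $U_b$ is uniform on $f^{-1}(b)$.

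We first explain the plan informally. Suppose that $f$ is a coin with a small nondeterministic circuit, and regard each string $y$ as a toss, with heads meaning $f(y)=1$. Heads can be proved, but we have no way to prove tails. A design turns a seed into many tosses. If an event is unlikely enough, we can choose the shifts so that it occurs for *no* seed.

For example, we can arrange that no seed gives only heads. Split the tosses of a seed into two groups. The statements "the first group is all heads" and "the second group is all heads" are then mutually exclusive, and each has a short proof when it is true. It is hard to tell which one holds. However, it may be that neither holds, so this is only a disjoint pair.

To obtain a language, we require the input to carry a certificate that one of the two statements holds. We make these certificates from further tosses, in such a way that they conceal which witness was used. That alone is not enough, since all witnesses for a given input give the same answer.

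We therefore certify a weaker assertion: one of the two statements holds, *or* $Q(u)=1$. Here $Q$ is any NP predicate and $u$ is a fixed string. If $Q(u)=0$, the extra clause is idle, and we get a language with short proofs on both sides. If $Q(u)=1$, the certificate could have been made from a witness for $u$, so it does not help in finding the answer. A small circuit that does find the answer is thus a proof that $Q(u)=0$. Either some $u$ gives a hard language, or the complement of $Q$ has short proofs.

The formal argument begins with the coins. The next lemma adapts the hardness amplification of O'Donnell [19] and of Healy, Vadhan, and Viola [12]. It will be important that the number of variables of $f$ does not depend on $\varepsilon$, and that the bound on $\mathrm{nsize}(f)$ does not depend on $S$.

**Lemma 3.2.** *Let $R$ have $n$ variables, let $\mathrm{nsize}(R)\le m$, and let $0<\varepsilon<1$. If $R$ is $(1/m)$-hard for size $\mathrm{poly}(m,S,1/\varepsilon)$, then there is an $(S,\varepsilon)$-coin $f$ on $N=2(n+1)^2$ variables with $\mathrm{nsize}(f)\le\mathrm{poly}(m,1/\varepsilon)$.*

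*Proof.* We may assume that $S>N$. Put $R'(0x)=R(x)$, and put $R'(1x)=1$ exactly when $x$ is among the first $|R^{-1}(0)|$ strings of length $n$. Then $R'$ is balanced, has $\mathrm{nsize}(R')=O(m)$, and is $\delta$-hard for the same size as $R$, where $\delta=1/(2m)$.

Let $\eta=\varepsilon/8$, and let $\ell$ be least with $(3/4)^\ell\cdot 2/\delta\le\eta^2$. Put $t=3^\ell$ and $\gamma=\eta/(2t)$, so that $t$ and $1/\gamma$ are at most $\mathrm{poly}(m,1/\varepsilon)$. Apply Lemma 2.2 to $R'$, with a sufficiently large size $S'=\mathrm{poly}(m,S,1/\varepsilon)$, to obtain $H$. Write

$$\chi=2R'-1,\qquad \beta=\mathbb E_H[\chi],\qquad \mu(x)=\delta2^{n+1}H(x)\in[0,1].$$

The two constant circuits show that $|\beta|\le2\gamma\le\frac12$. Define a randomized map $\tilde R$ as follows. With probability $\mu(x)$, let $\tilde R(x)=R'(x')$ for a fresh sample $x'$ from $H$. Otherwise let $\tilde R(x)=R'(x)$.

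Let $D$ be a circuit of size less than $S'$, and write $D_b(x)=D(x,b)$. For uniform $x$,

$$\mathbb E\big[D(x,R'(x))-D(x,\tilde R(x))\big]=\delta\,\mathbb E_H\Big[(\chi-\beta)\,\frac{D_1-D_0}{2}\Big].$$

The hard-core property gives $|\mathbb E_H[\chi\cdot(2D_b-1)]|\le2\gamma$ for both $b$. Hence the right side has absolute value at most $2\gamma$.

Let $\mathrm{Maj}$ be the complete depth-$\ell$ tree of three-input majority gates. Given an $(n+1,t)$-design, put

$$g(\rho)=\mathrm{Maj}\big(R'(y_1(\rho)),\dots,R'(y_t(\rho))\big),$$

and define $\tilde g$ in the same way from $\tilde R$. By Lemma 2.4, the probabilities with which a circuit of size at most $S$ agrees with $g$ and with $\tilde g$ differ by at most $2t\gamma=\eta$. This holds for every choice of shifts.

To choose the shifts, first feed the tree with $\tilde R(x_1),\dots,\tilde R(x_t)$ for independent uniform $x_i$. Label each node with the conditional expectation of its $\pm1$ value, given $x_1,\dots,x_t$. A leaf has label $(1-\mu)\chi+\mu\beta$. This label has mean $0$, and its second moment satisfies

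$$v_0\le 1-\delta+\delta|\beta|\le1-\delta/2.$$

A node whose children have labels $\xi_1,\xi_2,\xi_3$ has label $(\xi_1+\xi_2+\xi_3-\xi_1\xi_2\xi_3)/2$, and the three labels are independent. All labels therefore have mean $0$, and their second moments at successive heights satisfy $v_{i+1}=(3v_i+v_i^3)/4$. Consequently

$$\frac{v_{i+1}}{1-v_{i+1}}=\frac{v_i}{1-v_i}\cdot\frac{3+v_i^2}{4+v_i+v_i^2}\le\frac34\cdot\frac{v_i}{1-v_i},$$

and so $v_\ell\le\eta^2$.

Random shifts make the $y_i(\rho)$ independent and uniform. By Cauchy–Schwarz and averaging, we can therefore fix shifts for which

$$\mathbb E_\rho\Big|\,\mathbb E[\,2\tilde g(\rho)-1\mid\rho\,]\,\Big|\le\eta.$$

Every function of $\rho$ then agrees with $\tilde g$ with probability within $\eta/2$ of $\frac12$. Thus every circuit of size at most $S$ agrees with $g$ with probability within $2\eta$ of $\frac12$.

In particular, $|\Pr[g=1]-\frac12|\le2\eta$. Overwrite $g$ with its minority value on the shortest initial segment of $\{0,1\}^N$ that makes it balanced, and call the result $f$. This changes at most a $2\eta$ fraction of the values. Every circuit of size at most $S$ agrees with $f$ with probability within $4\eta=\varepsilon/2$ of $\frac12$, so $f$ is an $(S,\varepsilon)$-coin. Since $\mathrm{Maj}$ is monotone, $\mathrm{nsize}(f)\le\mathrm{poly}(m,t)$. ∎

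Our first use of a coin is a version of the construction in [9].

**Construction 3.3.** Let $f$ be a balanced function of $N$ variables, and let $t_0=2N^2+1$.

1. Fix an $(N,t_0)$-design such that every seed $\rho$ has $f(y_i(\rho))=0$ for some $i$. Random shifts fail to achieve this with probability at most $2^{2N^2}2^{-t_0}=\frac12$.
2. For $b\in\{0,1\}$, and with $z$ ranging over $\{0,1\}^{t_0}$, let
$$A_b=\{(\rho,z)\mid f(y_i(\rho))=1\text{ for every }i\text{ with }z_i=b\}.$$
3. For uniform $\rho$, let $X_1=(\rho,(f(y_i(\rho)))_i)$ and $X_0=(\rho,(1-f(y_i(\rho)))_i)$.

**Lemma 3.4.** *The sets $A_0$ and $A_1$ are disjoint, $\mathrm{nsize}(A_b)\le\mathrm{poly}(\mathrm{nsize}(f))$, and $X_b$ always lies in $A_b$. If $f$ is an $(S',\varepsilon)$-coin with $S'=S+\mathrm{poly}(N)$ and $\varepsilon=1/(10t_0)$, then $X_0\approx_{S,1/10}X_1$.*

*Proof.* A point of $A_0\cap A_1$ would have $f(y_i(\rho))=1$ for all $i$, which the design excludes. A witness for $A_b$ is a list of witnesses for $f$, and $X_b\in A_b$ by definition. For any circuit $D$ and uniform $y$,

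$$\mathbb E\big[D(y,f(y))-D(y,1-f(y))\big]=\tfrac12\sum_{b\in\{0,1\}}\mathbb E\big[D(U_b,b)-D(U_{1-b},b)\big].$$

Hence $(y,f(y))\approx_{S',\varepsilon}(y,1-f(y))$, and Lemma 2.4 gives the last assertion. ∎

Our second use of a coin produces certificates. A sparse random set of triples is almost always a matching of predictable size. We hide such a set among the tails, and we show that it lies inside a given hypergraph by exhibiting heads everywhere else.

**Construction 3.5.** Let $f$ be a balanced function of $N$ variables, and let $k\ge2$ be a power of two. Put

$$\lambda=256k^2,\qquad r=256k+128,\qquad q=16\lambda^2,\qquad j=\log(q^3/\lambda).$$

Let $\Gamma$ be the group of triples of permutations of $[q]$, acting coordinatewise on the set $[q]^3$ of *cells*. For $T\subseteq[k]^3$, let $T^*\subseteq[q]^3$ be the union of the $r$ copies $T+(ik,ik,ik)$, $0\le i<r$.

1. A *board* $Y$ assigns $j$ strings in $\{0,1\}^N$ to each cell. It is thus a string of length $B=q^3jN$.
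2. A cell is *lit* if $f(y)=1$ for one of its strings $y$, and *dark* otherwise. A witness for a lit cell is the position of such a $y$ together with a witness that $f(y)=1$.
3. Let $Z(Y)$ be the set of dark cells. The board is *good* if $Z(Y)$ is a matching and $r(k-1)<|Z(Y)|\le rk$.
4. A *display* for $(T,Y)$ is an element $\pi\in\Gamma$ together with a witness for every cell outside $\pi(T^*)$.

**Observation 3.6.**

1. *A uniform board is good with probability at least $7/8$.*
2. *If $Y$ is good and $(T,Y)$ has a display, then $T$ has a perfect matching.*

*Proof.* Cells are dark independently with probability $\lambda/q^3$, so $|Z(Y)|$ has mean $\lambda$ and variance at most $\lambda$. We have $rk=\lambda+128k$ and $r(k-1)<\lambda-128k$. By Chebyshev's inequality, the size condition fails with probability at most $1/64$. At most $3q^5/2$ pairs of cells agree in a coordinate, so the matching condition fails with probability at most $3\lambda^2/(2q)=3/32$. These bounds sum to less than $1/8$.

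A display shows that $Z(Y)\subseteq\pi(T^*)$. If $Y$ is good, then $T^*$ contains a matching with more than $r(k-1)$ elements. One of the $r$ copies of $T$ contains $k$ of them. ∎

**Construction 3.7.** Continue with the notation of Construction 3.5, and put $t=4B^2+2$.

1. Fix a $(B,t)$-design such that, for every seed $\rho$, more than half of the boards $y_i(\rho)$ are good. Under random shifts a given seed fails with probability at most $2^t8^{-t/2}=2^{-2B^2-1}$, so such a design exists.
2. A *certificate* for $T\subseteq[k]^3$ is a seed $\rho$ together with displays for $(T,y_i(\rho))$ for more than half of the indices $i$. Certificates are encoded at a fixed length, with unused slots left blank.
3. Let $\Delta=\{(i,i,i)\mid i\in[rk]\}$. A random *key* $\kappa$ consists of a uniform seed $\rho$ and, for each good board $Y=y_i(\rho)$, the following data:
   - an element $\sigma_i\in\Gamma$, chosen independently and uniformly subject to $Z(Y)\subseteq\sigma_i(\Delta)$;
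   - the lexicographically first witness for each lit cell.
4. Let $M$ be a perfect matching of $T$. Let $\tau_M\in\Gamma$ send each $(i_1,i_2,i_3)\in M^*$ to $(i_1,i_1,i_1)$ and fix all points above $rk$ in each coordinate. The string $\Pi(\kappa,T,M)$ consists of $\rho$ and, for each good board, the element $\pi_i=\sigma_i\tau_M$ together with the key's witnesses for the cells outside $\pi_i(T^*)$.

The witnesses required in part 4 are available, because

$$Z(y_i(\rho))\subseteq\sigma_i(\Delta)=\pi_i(M^*)\subseteq\pi_i(T^*).$$

Keys may be hard to sample, but their distribution depends on neither $T$ nor $M$.

**Lemma 3.8.**

1. *Circuits of size $\mathrm{poly}(k,\mathrm{nsize}(f))$ can check certificates and can compute $\Pi(\kappa,T,M)$ from $\kappa$, $T$, and $M$.*
2. *If $T$ has a certificate, then it has a perfect matching. If $M$ is a perfect matching of $T$, then $\Pi(\kappa,T,M)$ is a certificate for $T$, for every key $\kappa$.*
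3. *Suppose that $f$ is an $(S',\varepsilon)$-coin with $S'=S+\mathrm{poly}(k,\mathrm{nsize}(f))$ and $\varepsilon=1/(20trkj)$. Then, for any two perfect matchings $M,M'$ of any $T$, and a random key $\kappa$,*
$$\Pi(\kappa,T,M)\approx_{S,1/10}\Pi(\kappa,T,M').$$

*Proof.* Part 1 is immediate from the construction. For part 2, more than half of the boards of a certificate have displays, and more than half are good. Some board has both properties, so Observation 3.6 applies. The string $\Pi(\kappa,T,M)$ has a display for every good board, so it is a certificate.

For part 3, let $F_M(Y)$ be the random display that Construction 3.7 produces from a good board $Y$, and let it be blank if $Y$ is not good. Then

$$\Pi(\kappa,T,M)=\big(\rho,F_M(y_1(\rho)),\dots,F_M(y_t(\rho))\big).$$

By Lemma 2.4, it suffices to show that, for uniform $Y$,

$$(Y,F_M(Y))\approx_{S',\,2rkj\varepsilon}(Y,F_{M'}(Y)).$$

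The two sides coincide when $Y$ is not good. We may therefore condition on $Y$ being good and on the value $z=|Z(Y)|$.

The set $Z=Z(Y)$ is now a uniform matching of size $z$. Given $Y$, the element $\pi$ in $F_M(Y)$ is uniform subject to $Z\subseteq\pi(M^*)$. Since $\Gamma$ acts transitively on matchings of size $z$, every $Z$ admits equally many $\pi$. Hence $(Z,\pi)$ is uniform among all pairs with $Z\subseteq\pi(M^*)$ and $|Z|=z$. Each $\pi$ occurs in exactly $\binom{rk}{z}$ such pairs, so $\pi$ is uniform on $\Gamma$.

Given $(Z,\pi)$, the contents of the cells are independent, each being uniform subject to being dark or lit as $Z$ prescribes. The display is determined by $\pi$ and the contents of the cells outside $\pi(T^*)$. None of those cells is in $Z$.

Now resample each cell of $Z$ as a uniform lit cell. Such a cell is obtained by choosing a uniform nonzero pattern $(b_1,\dots,b_j)$ and drawing its strings independently from $U_{b_1},\dots,U_{b_j}$. Once the patterns are fixed, the resampling changes at most $rkj$ independent strings from $U_0$ to $U_1$ and leaves the display alone. Change these strings one at a time, wiring everything else into the distinguisher. The acceptance probability of a circuit of size at most $S'$ changes by at most $rkj\varepsilon$ in total.

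The resulting distribution consists of a uniform fully lit board, an independent uniform $\pi$, and the first witnesses for the cells outside $\pi(T^*)$. It does not depend on $M$. Applying the same argument to $M'$ completes the proof. ∎

The two constructions combine to give a dichotomy for finite functions.

**Theorem 3.9.** *There is an integer $a\ge1$ with the following property. Let $m,S\ge2$ be integers, and let $R$ and $Q$ be Boolean functions with $\mathrm{nsize}(R),\mathrm{nsize}(Q)\le m$. If $R$ is $(1/m)$-hard for size $(mS)^a$, then at least one of the following holds.*

1. *Some Boolean function $h$ has $\mathrm{bisize}(h)\le m^a$ and $\mathrm{size}(h)>S$.*
2. *$\mathrm{nsize}(\neg Q)\le(mS)^a$.*

*Proof.* We obtain two coins $f_1,f_2$ from $R$ by Lemma 3.2. Both have the same number $N\le8m^2$ of variables. Their parameters are chosen in the following order.

First put $\varepsilon_1=1/(10t_0)$. Construction 3.3, applied to $f_1$, will supply $A_0,A_1,X_0,X_1$. Whatever size $f_1$ is required to fool, the predicate

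$$x\in A_0\quad\text{or}\quad x\in A_1\quad\text{or}\quad Q(u)=1\tag{3.1}$$

has a nondeterministic circuit of size $\mathrm{poly}(m)$, whose witnesses name a clause and give a witness for it. This size bound determines $k\le\mathrm{poly}(m)$ in Lemma 2.3. Write $T(u,x)$ and $M(u,x,w)$ for the maps that the lemma provides.

Next, $k$ and $N$ determine the numbers $r,j,t$ in Constructions 3.5 and 3.7, which we apply to $f_2$. Put $\varepsilon_2=1/(20trkj)$. Then $1/\varepsilon_2\le\mathrm{poly}(m)$, and so $\mathrm{nsize}(f_2)\le\mathrm{poly}(m)$. None of these bounds depends on $S$.

Finally, choose a sufficiently large $S'=\mathrm{poly}(m,S)$, and let $f_i$ be an $(S',\varepsilon_i)$-coin. Lemma 3.2 provides both coins if $a$ is large enough. Assume that alternative 1 fails. We will prove alternative 2.

A random *trial* $(b,x,w,\kappa)$ consists of a fair bit $b$, a sample $x$ from $X_b$, the first witness $w$ for the clause $x\in A_b$ of (3.1), and an independent key $\kappa$. This distribution does not depend on $u$. A circuit $C$ *passes the trial at $u$* if

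$$C\big(x,\ \Pi(\kappa,T(u,x),M(u,x,w))\big)=b.$$

**Claim 1.** *If $Q(u)=0$, then some circuit of size at most $S$ passes every trial at $u$.*

Let $h_u(x,p)=1$ if and only if $p$ is a certificate for $T(u,x)$ and $x\in A_1$. By Lemmas 3.8 and 2.3, a certificate implies (3.1). Since $Q(u)=0$ and $A_0\cap A_1=\emptyset$, it implies that $x$ is in exactly one of $A_0$ and $A_1$. Therefore

$$h_u(x,p)=0\iff p\text{ is not a certificate for }T(u,x),\ \text{ or }\ x\in A_0.$$

It follows that $\mathrm{bisize}(h_u)\le\mathrm{poly}(m)$, which is at most $m^a$ for large enough $a$. Since alternative 1 fails, $h_u$ has a circuit of size at most $S$. In every trial the certificate is valid and $x\in A_b$, so this circuit passes.

**Claim 2.** *If $Q(u)=1$, then every circuit $C$ of size at most $S$ passes a random trial at $u$ with probability less than $2/3$.*

Fix a witness $w_u$ for the clause $Q(u)=1$. For each fixed $(b,x,w)$, both $M(u,x,w)$ and $M(u,x,w_u)$ are perfect matchings of $T(u,x)$. By Lemma 3.8, replacing $w$ by $w_u$ changes the probability of passing by at most $1/10$. After this replacement, fix $\kappa$. The map

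$$x\mapsto C\big(x,\ \Pi(\kappa,T(u,x),M(u,x,w_u))\big)$$

has a circuit of size $S+\mathrm{poly}(m)$. By Lemma 3.4, it outputs $b$ with probability at most $\frac12+\frac1{20}$. The original probability is thus at most $13/20$, which proves the claim.

There are at most $2^{m+O(S\log S)}$ pairs $(u,C)$ in which $C$ has size at most $S$. By Claim 2 and a union bound, there is a fixed list of $O(m+S\log S)$ trials such that, whenever $Q(u)=1$, no such $C$ passes all of them at $u$. Together with Claim 1, this gives

$$Q(u)=0\iff\text{some circuit of size at most }S\text{ passes all the listed trials at }u.$$

Wire the listed trials, including their keys, into a nondeterministic circuit that guesses $C$ and checks this condition. Its size is $\mathrm{poly}(m,S)$, which is at most $(mS)^a$ for large enough $a$. ∎

Taking $Q=R$ makes both alternatives useful.

**Theorem 3.10** (main theorem). *If NP, or even NP/poly, contains a language that is hard on average, then*

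$$\mathrm{NP/poly}\cap\mathrm{coNP/poly}\neq\mathrm{P/poly}.$$

*Proof.* Assume that the two classes are equal, and take $e$ from Lemma 2.5. We show that there is a constant $d$ with the following property.

> (∗) If $m\ge2$ and $\mathrm{nsize}(R)\le m$, then some circuit of size at most $m^d$ computes $R$ on all but at most a $1/m$ fraction of inputs.

Put $S=m^{ae}$. If $R$ is not $(1/m)$-hard for size $(mS)^a$, then it has an approximating circuit of that size. Otherwise, apply Theorem 3.9 with $Q=R$. Lemma 2.5 excludes alternative 1, so $\mathrm{bisize}(R)\le(mS)^a$. A second use of Lemma 2.5 gives $\mathrm{size}(R)\le(mS)^{ae}$. Thus (∗) holds with $d=ae(1+ae)$.

Now let $L\in$ NP/poly, and let $c$ be any constant. Choose an integer $c'\ge\max\{c,1\}$ with $\mathrm{nsize}(L_n)\le n^{c'}$ for all large $n$. By (∗), the function $L_n$ is not $n^{-c}$-hard for size $n^{c'd}$ at any large $n$. Hence $L$ is not hard on average. ∎

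## 4 One-Way Functions and Exponential Hardness

We now connect the main theorem with two other hypotheses. For the first, a weak notion of security suffices, in which inversion need only be hard at infinitely many lengths.

**Definition 4.1.** A family of functions $F_n$ on $\{0,1\}^n$, computed by polynomial-size circuits, is *one-way* if no polynomial-size circuit family finds a preimage of $F_n(x)$, for uniform $x$, with probability at least $n^{-O(1)}$ at all large $n$.

**Theorem 4.2.** *If a one-way function exists, then NP/poly ∩ coNP/poly ≠ P/poly.*

*Proof.* Assume that the classes are equal, so that (∗) holds. We invert $F=F_n$ by the hashing method of Impagliazzo and Levin [16]. Choose $0\le i\le n$ so that

$$X=\{x\mid 2^i\le|F^{-1}(F(x))|<2^{i+1}\}$$

has at least $2^n/(n+1)$ elements. Let $g$ and $g'$ be independent uniform affine maps over $\mathbb F_2$, with $n-i+3$ and $i+3$ output bits, respectively. Call $x$ a *solution* if $g(F(x))=0$ and $g'(x)=0$.

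Each $x$ is a solution with probability $2^{-n-6}$. Given that $x\in X$ is a solution, pairwise independence bounds the expected number of other solutions by

$$2^{i+1}2^{-i-3}+2^n2^{-n-6}<\tfrac12.$$

Put $\alpha=2^{-8}/(n+1)$. With probability at least $2\alpha$, there is exactly one solution and it lies in $X$.

For each $l\in[n]$, the predicate "some solution has $l$th bit 1" is a function of $(g,g')$ with a nondeterministic circuit of polynomial size. Apply (∗) to these $n$ predicates, with a polynomially bounded $m\ge n/\alpha$. We obtain a polynomial-size circuit $C$ such that $C(g,g')$ is a solution in $X$ with probability at least $\alpha$.

On input $y$, the inverter samples $(g,g')$ conditioned on $g(y)=0$ and outputs $C(g,g')$. The conditioning event has probability $2^{i-n-3}$, and each $y\in F(X)$ occurs as an input with probability at least $2^{i-n}$. The inverter therefore succeeds with probability at least

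$$\sum_{y\in F(X)}2^{i-n}\,2^{n-i+3}\,\Pr\big[g(y)=0\text{ and }F(C(g,g'))=y\big]\ge8\alpha.$$

Fixing its random choices shows that $F$ is not one-way. ∎

All losses in Theorem 3.9 are polynomial, so stronger hypotheses give correspondingly stronger bounds.

**Theorem 4.3.** *Let $R,Q\in$ NP/poly and $c,\alpha>0$. Suppose that, for all large $n$, the function $R_n$ is $n^{-c}$-hard for size $2^{n^\alpha}$ and $\mathrm{nsize}(\neg Q_n)>2^{n^\alpha}$. Then there are $\beta>0$ and $L\in$ NP/poly ∩ coNP/poly such that $\mathrm{size}(L_\ell)>2^{\ell^\beta}$ for all large $\ell$.*

*Proof.* Choose an integer $c'\ge c$ such that $m=n^{c'}$ bounds $\mathrm{nsize}(R_n)$ and $\mathrm{nsize}(Q_n)$ for large $n$. Put $S=\lfloor2^{n^\alpha/(2a)}\rfloor$, so that $(mS)^a\le2^{n^\alpha}$ for large $n$. Alternative 2 of Theorem 3.9 then fails. Hence there is a function $h_n$ with $\mathrm{bisize}(h_n)\le n^{ac'}$ and $\mathrm{size}(h_n)>S$.

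Let $L_\ell$ be $h_n$ padded with dummy variables, where $n=\lfloor\ell^{1/(ac')}\rfloor$. Any positive $\beta<\alpha/(ac')$ works. ∎

```
  one-way functions exist            NP is hard on average
               \                          /
    Theorem 4.2 \                        / Theorem 3.10
                 v                      v
              NP/poly ∩ coNP/poly ≠ P/poly
                            |
                            v
     some disjoint NP/poly pair is P/poly-inseparable
                            |
                            v
                       NP ⊈ P/poly
```

**Figure 1.** The two implications proved here, followed by two immediate ones.

## 5 Advice and Black-Box Barriers

Theorem 4.2 does not conflict with the impossibility result of [4], because our argument is not fully black-box. The construction uses advice that depends on the hard function, and it passes a circuit for that function through an NP-completeness reduction. The proof also uses the description of an adversary's circuit as a witness.

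The two nondeterministic circuits for $h_u$ are guaranteed to be complementary only when the advice is correct. We therefore obtain a language in NP/poly ∩ coNP/poly, and we do not claim that the uniform class NP ∩ coNP contains a language outside P/poly. We expect that further hypotheses would remove the advice.

**Conjecture 5.1.** *Suppose that there are one-way functions secure against polynomial-size circuits at all large lengths, that E requires SAT-oracle circuits of size $2^{\Omega(n)}$, and that there is no optimal propositional proof system. Then P ≠ NP ∩ coNP.*

The advice has three parts. The shifts are found by probabilistic arguments, and similar advice is removed by derandomization in [13]. The string $u$ is a false statement that is hard to refute, and [14] obtains uniform sequences of such statements from the nonexistence of optimal proof systems. The remaining advice consists of counts, such as those used to balance the coins. A proof of the conjecture along these lines would have to eliminate those counts, and also replace the stored trials in Theorem 3.9 by a uniform test.
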